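\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cor}{cor}

\title{The Pythagoras number of $\Q(x,y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Pythagoras number of a field is the least $n$ such that every sum
of squares in the field is a sum of $n$ squares. For $\Q(x,y)$ it has
been known to be 6, 7 or 8. We prove that it is 7. The upper bound
holds for all fields of transcendence degree two over $\Q$, and comes
from the fact that the nonreal ones have level at most 4.
\end{abstract}

\section*{Introduction}

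How many squares of rational functions over $\Q$ are needed to write
a nonnegative polynomial in two variables with rational coefficients?
This case of the quantitative form of Hilbert's 17th problem has
remained open (cf. [Pf], Chap. 7). It asks for $p(\Q(x,y))$, where the
{\it Pythagoras number} $p(K)$ of a field $K$ is the least $n$ such
that every sum of squares in $K$ is a sum of $n$ squares. We show that
$$
p(\Q(x,y)) = 7.
$$

We have $p(\Q)=4$ by Euler and Lagrange and $p(\Q(x))=5$ by Pourchet
([Po]). Benoist ([B]) proved that $p(K)\leq 5$ for every field $K$ of
transcendence degree one over $\Q$. In two variables the following
bounds were known.
\begin{enumerate}
\item (Cassels [C]) If $K$ is a real field, then $p(K(y))\geq p(K)+1$.
Hence $p(\Q(x,y))\geq 6$.

\item (Colliot-Th\'el\`ene and Jannsen [CJ], see also [J]) If $K$ has
transcendence degree two over $\Q$, then $p(K)\leq 8$.
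\end{enumerate}

We improve both. Recall that the {\it level} $s(F)$ of a nonreal field
$F$ is the least number of squares with sum $-1$. The second result
gives $s(F)\leq 8$ for nonreal function fields of surfaces over number
fields. Jannsen and Sujatha ([JS]) obtained the bound 4 for a large
class of surfaces. We prove it for all surfaces, and this is what
saves one square.

\paragraph*{Theorem.} (i) Every nonreal field of transcendence degree
at most two over $\Q$ has level at most 4. Every field of
transcendence degree at most two over $\Q$ has Pythagoras number at
most 7.

(ii) The polynomial $(x^2+15)(x^2+y^2+16)$ is not a sum of six squares
in $\Q(x,y)$.

\vskip 5mm

It follows that $p(K)=7$ for the function field $K$ of any smooth
projective surface over $\Q$ with a closed point of odd degree (4.4).
For the remaining surfaces we prove only the upper bound.

For (i) we fibre a surface without real points over the line. By a
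theorem of Witt, each real fibre carries a real divisor class which
contains no real divisor. Such classes are studied in [GH], and they
underlie the work of Cassels, Ellison and Pfister ([CEP]) on $\R(x,y)$.
The key point is that they can be chosen algebraically along the whole
circle $\PP^1(\R)$. This allows us to write the symbol
$(-1)\cdot(-1)\cdot(-1)$ as a sum of corestrictions of zero. The device
of obtaining a slot of a degree three symbol from the norm of a
function with controlled divisor, and then computing residues, is also
used by Parimala and Suresh ([PS], \S 3). For (ii) we use the
Cassels--Pfister theorem to pass to one variable. There Hilbert
reciprocity gives a contradiction, by a computation on a Ch\^atelet
surface of the kind first made by Iskovskikh ([I]).

\section*{1. Preliminaries}

We collect here the facts on quadratic forms, Galois cohomology and
Picard schemes which we need. General references are [L], [GMS] and
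[BLR]. All fields have characteristic zero.

Let $K$ be a field. We write $H^n(K)$ for $H^n(K,\Z/2\Z)$ and $(a)$
for the class of $a\in K^*$ in $H^1(K)$, and we put $\rho=(-1)$. The
class of the quaternion algebra $(a,b)$ in $\Br(K)$ is identified with
$(a)\cdot(b)$. The symbol $(-a)\cdot(-b)\cdot(-c)$ depends only on the
isometry class of the Pfister form
$\qf{1,a}\otimes\qf{1,b}\otimes\qf{1,c}$ ([A]). The symbol
$(a)\cdot(b)\cdot(c)$ is zero if and only if $c$ is a reduced norm
from $(a,b)$ ([MS], \S 12). In particular
$$
\rho^3=0 \mbox{ in } H^3(K) \iff -1 \mbox{ is a sum of four squares in } K.
$$

A discrete valuation $v$ of $K$ with residue field $\kappa(v)$ of
characteristic zero has a residue map
$\partial_v:H^3(K)\to H^2(\kappa(v))$. For units $u_1,u_2$ and
$a\in K^*$ we have
$$
\partial_v((u_1)\cdot(u_2)\cdot(a))=v(a)\,(\bar u_1)\cdot(\bar u_2).
$$
A class is {\it unramified} at $v$ if its residue is zero. If $E/K$ is
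finite, the corestriction of a class which is unramified at all
extensions of $v$ to $E$ is unramified at $v$. A class in $H^3(k(t))$
which is unramified at all closed points of $\PP^1_k$ comes from
$H^3(k)$ ([GMS], Part I, \S\S 7--9). If $k$ is a number field, then
$H^3(k)\to\bigoplus_{v\ {\rm real}}H^3(k_v)$ is an isomorphism ([NSW],
8.6.10).

We write $n\qf{1}$ for the sum of $n$ squares. Recall that a Pfister
form $\pi$ satisfies $a\pi\simeq\pi$ for each nonzero value $a$ of
$\pi$, and that it is hyperbolic if it is isotropic. The next lemma is
standard.

\paragraph*{Lemma 1.1} Let $K$ be a real field and $f\in K^*$ a sum of
squares. If $s(K(\sqrt{-f}))\leq 4$, then $f$ is a sum of seven
squares in $K$.

\paragraph*{Proof.} The Pfister form $8\qf{1}$ is anisotropic over $K$
and hyperbolic over $K(\sqrt{-f})$. So $8\qf{1}\simeq\qf{1,f}\otimes q$
for some form $q$ ([L], VII.3.2). After scaling by a nonzero value of
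$q$, we see that $\qf{1,f}$ is a subform of $8\qf{1}$. By Witt
cancellation $7\qf{1}$ represents $f$. \hfill $\Box$

\vskip 5mm

Let $C$ be a smooth, projective, geometrically integral curve over
$K$, with Picard scheme $\Pic_{C/K}$. There is an exact sequence
$$
0\to\Pic(C)\to\Pic_{C/K}(K)\stackrel{\delta}{\longrightarrow}\Br(K)\to\Br(K(C)),
$$
compatible with extensions of $K$. If $K=\R$ and $C(\R)=\emptyset$,
then $-1$ is a sum of two squares in $\R(C)$ (Witt [W]). So in this
case $\delta$ is not zero.

Let $U$ be a smooth curve over $K$ and $\calc\to U$ a smooth projective
family of geometrically integral curves. For each $m$, the relative
Picard scheme $P=\Pic^m_{\calc/U}$ of degree $m$ is smooth and
projective over $U$. On points of $P$, the map $\delta$ is given by
evaluating a single class in $\Br(P)$, the obstruction to a universal
line bundle ([BLR], Chaps. 8 and 9). Hence, for $K\subset\R$, the map
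$\delta:P(\R)\to\Br(\R)$ is locally constant (cf. [CS], Chap. 10).

\section*{2. Real curves over a circle}

In this section we prove a version of Witt's theorem for a family of
curves parametrized by $\PP^1(\R)$.

Let $S^1$ be the circle $\xi^2+\eta^2=1$ in $\R^2$. Let $\caln$ be the
field of those real meromorphic functions on $S^1$ which are algebraic
over $\Q(\xi)$. It contains $\eta$ and the field $\R_0$ of real
algebraic numbers. Call a point of $S^1$ {\it general} if its
coordinate $\xi$ is transcendental. The minimal polynomial of
$g\in\caln^*$ over $\Q(\xi)$ shows that $g$ has neither a zero nor a
pole at a general point. Thus evaluation at a general point is an
embedding $\caln\to\R$.

\paragraph*{Lemma 2.1} Let $\beta\in\Br(\caln)$. If the image of
$\beta$ in $\Br(\R)$ is nonzero at every general point, then
$\beta=(-1,-1)$.

\paragraph*{Proof.} The field $\caln(\sqrt{-1})$ is algebraic over
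$\overline{\Q}(\xi)$, so it splits $\beta$ by Tsen's theorem. Hence
$\beta=(-1,-g)$ for some $g\in\caln^*$. By hypothesis $g$ is positive
at the general points, which are dense. So the zeros and poles of $g$
have even order. They are finitely many points $(\xi_j,\eta_j)$ with
coordinates in $\R_0$. The function $(\xi-\xi_j)^2+(\eta-\eta_j)^2$
has a double zero at $(\xi_j,\eta_j)$ and no other zero on $S^1$.
Dividing $g$ by powers of these functions, we get an analytic function
which is positive everywhere. Its positive square root lies in
$\caln$. Therefore $g$ is a norm from $\caln(\sqrt{-1})$, and
$\beta=(-1,-1)$. \hfill $\Box$

\paragraph*{Lemma 2.2} Let $V\subset\mathbf{A}^N$ be a smooth closed
subvariety defined over $\R_0$. Every continuous map
$\gamma_0:S^1\to V(\R)$ is homotopic in $V(\R)$ to an analytic map
whose coordinates lie in $\caln$.

\paragraph*{Proof.} This is the usual approximation by Nash maps. On
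some open neighbourhood $W$ of $V(\R)$ in $\R^N$, the map $r$ which
sends a point to the nearest point of $V(\R)$ is well defined and
analytic. Choose a polynomial map $\gamma_1:S^1\to\R^N$ with rational
coefficients, so close to $\gamma_0$ that the segments joining
$\gamma_0$ to $\gamma_1$ lie in $W$. Then $\gamma=r\circ\gamma_1$ is
analytic and homotopic to $\gamma_0$. By the Tarski--Seidenberg
theorem its graph is a semialgebraic set defined over $\R_0$. So each
coordinate of $\gamma$ satisfies a nontrivial polynomial equation over
$\R_0[\xi]$ on an arc, and then on all of $S^1$. \hfill $\Box$

\paragraph*{Proposition 2.3} Let $k\subset\R$ be a number field and
$U\subset\PP^1_k$ an open set containing $\PP^1(\R)$. Let $\calc\to U$
be a smooth projective family of geometrically integral curves with
$\calc(\R)=\emptyset$, and let $C$ be its generic fibre, a curve over
$k(t)$. Then there exist a finite extension $E$ of $k(t)$, with smooth
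projective model $B$ over $k$, and a connected component $O$ of
$B(\R)$ such that
\begin{enumerate}
\item the map of circles $O\to\PP^1(\R)$ has odd degree;
\item $\rho^2=0$ in $H^2(E(C))$.
\end{enumerate}
The curve $B$ is not required to be geometrically integral.

\paragraph*{Proof.} After removing the point $t^2+1=0$, we may assume
that $U$ is affine. By Witt's theorem, applied to one real fibre, we
can choose $m$ such that for $P=\Pic^m_{\calc/U}$ the set
$$
Z=\{z\in P(\R)\mid\delta(z)\neq 0\}
$$
is not empty. It is open and closed in $P(\R)$. So $Z\to\PP^1(\R)$ is
a proper submersion, and hence a locally trivial fibration with
nonempty fibres.

The fibres are connected. Indeed, let $a\in\PP^1(\R)$ and let $J$ be
the Jacobian of the real curve $\calc_a$. The fibre $Z_a$ is a coset
of the subgroup of $J(\R)$ formed by the classes of real divisors of
degree zero. Since $\calc_a$ has no real point, every such divisor is
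of the form $D+\overline D$, with $D$ a complex divisor of degree
zero. So this subgroup is a continuous image of $J(\C)$, which is
connected.

A locally trivial fibration over a circle with path connected fibres
has a section. Hence there is a loop $\gamma:S^1\to Z$ whose
projection $\tau:S^1\to\PP^1(\R)$ has odd degree. Embed $P$ as a closed
subscheme of $\PP^N\times U$. The complement in $P$ of the quadric
$\sum X_i^2=0$ is affine and contains $P(\R)$. By (2.2) we may
therefore assume that $\gamma$ is given by a point of $P(\caln)$. The
function $\tau\in\caln$ is not constant, so $t\mapsto\tau$ is a
$k$-embedding of $k(t)$ in $\caln$. Thus $\gamma$ is an $\caln$-point
of $\Pic_{C/k(t)}$.

At a general point $\theta$ of $S^1$, the class
$\delta(\gamma)\in\Br(\caln)$ has image $\delta(\gamma(\theta))\neq 0$.
By (2.1), $\delta(\gamma)=(-1,-1)$. So $(-1,-1)$ splits over
$\caln(C)$. As $\caln$ is algebraic over $k(t)$, it splits over $E(C)$
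for some finite extension $E\subset\caln$ of $k(t)$.

Since $B$ is projective, the inclusion $E\subset\caln$ defines an
analytic map $S^1\to B(\R)$. Let $O$ be the component containing its
image. The map $\tau$ factors through $O$, so $O\to\PP^1(\R)$ has odd
degree. \hfill $\Box$

\section*{3. The level of a surface}

Throughout this section $k$ is a number field with at least one real
place, unless otherwise stated.

\paragraph*{Lemma 3.1} Let $X$ be a smooth, projective, geometrically
integral surface over $k$ with $X(k_v)=\emptyset$ for all real places
$v$. Then there exist an open set $U\subset\PP^1_k$ and a smooth
projective family $\calc\to U$ of geometrically integral curves such
that $k(\calc)=k(X)$ and, for all real $v$, $U(k_v)=\PP^1(k_v)$ and
$\calc(k_v)=\emptyset$.

\paragraph*{Proof.} Let $V$ be the space of sections of the third
power of a very ample line bundle on $X$, and let $N=\dim V$. The
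first order jets of a section at two distinct geometric points can be
prescribed independently.

Fix a real place $v$. A point $x\in X(\C)$ is distinct from its
conjugate. Hence the sections in $V\otimes k_v$ which vanish to order
at least two at $x$ form a real subspace of codimension 6. Let
$\Delta_v$ be the union of these subspaces. As $X(\C)$ is compact of
real dimension 4, $\Delta_v$ is a closed semialgebraic cone of
dimension at most $N-2$. The pairs $(s_0,s_1)$ for which some
nontrivial real linear combination lies in $\Delta_v$ form a closed
semialgebraic set of dimension at most $1+(N-2)+N<2N$.

By weak approximation there is a pair $(s_0,s_1)\in V^2$ which avoids
this set for every real $v$. All real members of the pencil $s_0=ts_1$
are then smooth. Let $U$ be the open set of smooth members and let
$\calc\subset X\times U$ be the total space over $U$. Smooth members
are ample, hence geometrically integral. In particular the pencil has
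no fixed component, and $\calc\to X$ is birational. \hfill $\Box$

\paragraph*{Lemma 3.2} Let $B$ be a smooth projective integral curve
over $k$, and let $T$ be the disjoint union of the spaces $B(k_v)$, $v$
real. Assign a sign to each connected component of $T$. Then there
exists $e\in k(B)^*$, without zeros or poles on $T$ and with the
assigned signs, such that $(e)\cdot\rho^2$ is unramified at all closed
points of $B$.

\paragraph*{Proof.} Let ${\rm Spec}(A)$ be an affine open subset of $B$
containing all real points. The compact space $T$ is the set of ring
homomorphisms $A\to\R$, so $A$ separates its points. By the
Stone--Weierstrass theorem there is $e_0\in A$ which has no zero on
$T$ and has the assigned signs.

By Riemann--Roch, choose $g\in A$ which has at each point outside
${\rm Spec}(A)$ a pole of order greater than that of $e_0$. Then $e_0$
is integral over $k[g]$ and $e_0/g^2$ is integral over $k[1/g]$. Hence
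there is a constant $c_0$ such that
$$
|e_0|_2\leq c_0\max(1,|g|_2)^2
$$
under every ring homomorphism $A\to\overline{\Q}_2$. Put
$$
e=1+g^2+2^Ne_0,
$$
with $N$ so large that $e$ has the sign of $e_0$ everywhere on $T$ and
that $|2^N|_2\,c_0<|4|_2$.

At the points outside ${\rm Spec}(A)$ the order of $e$ is that of
$g^2$, so the residue of $(e)\cdot\rho^2$ is zero. It remains to show
that $(-1,-1)$ splits over the residue field $\kappa(Q)$ of each zero
$Q$ of $e$. This number field has no real place. In any of its dyadic
completions we have
$$
|1+g(Q)^2|_2<|4|_2\max(1,|g(Q)|_2)^2.
$$
This forces $|g(Q)|_2=1$, and then $-1$ is a square in that completion
by Hensel's lemma. The algebra $(-1,-1)$ is also split at all finite
places which are not dyadic. By the Hasse principle it is split over
$\kappa(Q)$. \hfill $\Box$

\paragraph*{Theorem 3.3} Let $F$ be a nonreal field of transcendence
degree at most two over $\Q$. Then $-1$ is a sum of four squares in
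$F$.

\paragraph*{Proof.} We may assume that $F$ is finitely generated.
Adjoining a variable does not change the level, so we may also assume
that the transcendence degree is two. Let $k$ be the algebraic closure
of $\Q$ in $F$ and $X$ a smooth projective model of $F$ over $k$. We
must show that $\rho^3=0$ in $H^3(F)$. If $k$ has no real place, then
$H^3(k)=0$ and we are done.

Suppose that $k$ has a real place. A real point of $X$ would give an
ordering of $F$, so $X(k_v)=\emptyset$ for all real $v$. Let
$\calc\to U$ be as in (3.1), with generic fibre $C$. Then
$F=k(t)(C)$.

Fix a real place $v$ and let $E$, $B$ and $O\subset B(k_v)$ be given
by (2.3). Choose $e\in E^*$ as in (3.2), negative on $O$ and positive
on every other component of $T$. Let $a=N_{E/k(t)}(e)$. The class
$$
(a)\cdot\rho^2=\cor_{E/k(t)}\big((e)\cdot\rho^2\big)\in H^3(k(t))
$$
is unramified on $\PP^1_k$. So it comes from a class $\zeta_v\in H^3(k)$.

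For all but finitely many $t_0\in k$, specialization gives
$\zeta_v=(a(t_0))\cdot\rho^2$, and the sign of $a(t_0)$ at a real
place $w$ is the product of the signs of $e$ at the points of $B(k_w)$
above $t_0$. Since $O\to\PP^1(k_v)$ has odd degree, this sign is
negative for $w=v$. It is positive for $w\neq v$. Thus $\zeta_v$ is
nonzero at $v$ and zero at the other real places. It follows that
$$
\rho^3=\sum_{v\ {\rm real}}\zeta_v\quad\mbox{in } H^3(k).
$$

On the other hand $F\otimes_{k(t)}E=E(C)$, so the image of $\zeta_v$
in $H^3(F)$ is $\cor_{E(C)/F}((e)\cdot\rho^2)$. This is zero, because
$\rho^2=0$ over $E(C)$. Hence $\rho^3=0$ in $H^3(F)$. \hfill $\Box$

\paragraph*{Corollary 3.4} If $K$ has transcendence degree at most two
over $\Q$, then $p(K)\leq 7$.

\paragraph*{Proof.} Suppose that $K$ is nonreal. Every element of $K$
is a difference of two squares, hence a sum of five squares by (3.3).
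Suppose that $K$ is real and that $f\in K^*$ is a sum of squares. Then
$K(\sqrt{-f})$ is nonreal, and we apply (3.3) and (1.1). \hfill $\Box$

\section*{4. The Pythagoras number}

We now turn to the lower bound. Proposition 4.1 removes one variable,
and Lemma 4.2 contains the local computations.

\paragraph*{Proposition 4.1} Let $K$ be a real field, $b,c\in K^*$ and
$\phi=\qf{1,1,c,c}$. Suppose that $c(y^2+b)$ is a sum of six squares
in $K(y)$. Then there exists $\lambda\in K^*$ such that
$8\qf{1}\simeq\phi\otimes\qf{1,\lambda}$ and $\qf{1}\perp\lambda\phi$
represents $b$.

\paragraph*{Proof.} The form $cy_1^2+cby_2^2$ is a sum of six squares
in $K(y_1,y_2)$. By the Cassels--Pfister subform theorem ([L], IX.2.8),
$\qf{c,cb}$ is a subform of the anisotropic form $6\qf{1}$. So
$8\qf{1}\simeq\qf{1,1,c}\perp\psi$, where $\psi$ represents $cb$.

Since $c$ is a sum of six squares, the hermitian form $\qf{1,1,1,1}$
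over $K(\sqrt{-1})$ has a diagonalization
$\qf{1,c,\lambda,\lambda'}$. Comparing determinants, we may take
$\lambda'=c\lambda$. Passing to the underlying quadratic forms, we get
$8\qf{1}\simeq\phi\perp\lambda\phi$. By Witt cancellation
$\psi\simeq\qf{c}\perp\lambda\phi$. As $c\phi\simeq\phi$, the form
$c\psi\simeq\qf{1}\perp\lambda\phi$ represents $b$. \hfill $\Box$

\vskip 5mm

Put
$$
A(s)=2s^2-s+2,\qquad B(s)=2s^2+s+2.
$$
Let $\sigma$ and $\sigma^{-1}$ be the roots $(1\pm\sqrt{-15})/4$ of
$A$. The roots of $B$ are $-\sigma$ and $-\sigma^{-1}$. Since
$-15\equiv 1\pmod 8$ and $\sigma+\sigma^{-1}=1/2$, we can fix an
embedding $\Q(\sigma)\subset\Q_2$ under which $\sigma\in 2\Z_2$.

\paragraph*{Lemma 4.2} Let $L$ be a finite extension of $\Q_p$. Let
$s\in L$ be such that $A(s)B(s)\neq 0$ and $(-1,-A(s)B(s))=0$ in
$\Br(L)$.
\begin{enumerate}
\item If $p\neq 2$, then $(-1,A(s))=0$.
\item If $p=2$, then $(-1,s^2-\sigma^2)=0$.
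\end{enumerate}

\paragraph*{Proof.} Let $v$ be the normalized valuation of $L$.

Suppose that $p\neq 2$. We may assume that $-1$ is not a square in
$L$. Then $(-1,a)=0$ if and only if $v(a)$ is even. If $v(s)<0$, then
$v(A(s))=2v(s)$. If $v(s)\geq 0$, then $A(s)$ and $B(s)$ are integral.
One of them is a unit, because $B(s)-A(s)=2s$ and $A(s)\equiv 2$
modulo $s$. The sum of their valuations is even, so both valuations
are even.

Suppose that $p=2$. For $u$ integral, $L(\sqrt{1-4u})$ is unramified
over $L$, so $(-1,1-4u)=0$. If $v(s)\leq 0$, we conclude from
$$
s^2-\sigma^2=s^2(1-\sigma^2s^{-2}).
$$
If $v(s)\geq 0$, we conclude from the hypothesis and the identity
$$
-A(s)B(s)=4\sigma^{-2}(s^2-\sigma^2)(1-\sigma^2s^2).
$$
\hfill $\Box$

\paragraph*{Proposition 4.3} The polynomial $f=(x^2+15)(x^2+y^2+16)$
is a sum of seven squares in $\Q[x,y]$, but not a sum of six squares
in $\Q(x,y)$.

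\paragraph*{Proof.} The polynomial $x^2(x^2+y^2+16)$ is a sum of three
squares, and $15(x^2+y^2+16)$ is a sum of four by Euler's identity.
Suppose that $f$ is a sum of six squares. We shall construct a
rational number $R$ for which the algebra $(-1,R)$ is ramified at
exactly one place.

Apply (4.1) with $K=\Q(x)$, $b=x^2+16$ and $c=x^2+15$. Let $v$ be the
$c$-adic valuation of $K$. Since $c\phi\simeq\phi$, we may assume that
$v(\lambda)=0$. The smooth affine quadric
$$
w^2+\lambda\phi(q_1,q_2,q_3,q_4)=b
$$
has a $K$-point, so its $K$-points are dense in its points over the
completion $K_v$. We have $b\equiv 1$ modulo $c$, and the conic
$w^2+\bar\lambda q_1^2=1$ over $\kappa(v)$ has a point with
$q_1\neq 0$. By Hensel's lemma and density, there is a $K$-point of
the quadric at which $b-w^2=\lambda\phi(q)$ is a unit at $v$. Write
$w=g/h$ with $g,h\in\Q[x]$ coprime, and put
$$
m=bh^2-g^2.
$$
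Then $c$ does not divide $m$. As $\phi$ is a Pfister form,
$m\phi\simeq\lambda\phi$. Hence $8\qf{1}\simeq\phi\otimes\qf{1,m}$ and
$$
(-1)\cdot(-c)\cdot(-m)=\rho^3\quad\mbox{in } H^3(\Q(x)).
$$
The isometry gives (a) below, and taking residues gives (b) and (c).
\begin{enumerate}
\item[(a)] $m\geq 0$ on $\R$.
\item[(b)] If $x_0$ is a root of $m$ of odd multiplicity, then
$(-1,-c(x_0))=0$ in $\Br(\Q(x_0))$.
\item[(c)] If $x_0$ is a root of $c$, then $(-1,-m(x_0))=0$ in
$\Br(\Q(x_0))$.
\end{enumerate}
By (a), $\deg m$ is even and $\deg g\leq\deg h+1$. Also $h$ has no
real root, since such a root would be a root of $g$. So $d=\deg h+1$
is odd.

We parametrize the conic $z^2=b$ by
$$
x=2(s-s^{-1}),\qquad z=2(s+s^{-1}).
$$
The substitution $s\mapsto-s^{-1}$ fixes $x$ and changes the sign of
$z$. Put
$$
M(s)=s^d\,(g(x)+h(x)z)\in\Q[s].
$$
Since $c=z^2-1$ and $d$ is odd, we have
$$
c=s^{-2}A(s)B(s),\qquad m=M(s)M(-s^{-1}).
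$$
In particular $M$ is coprime to $AB$.

The order of $M$ at $s=0$ is even. Indeed, let $g_d$ and $h_{d-1}\neq 0$
be the coefficients of $x^d$ in $g$ and of $x^{d-1}$ in $h$. The degree
of $M$ is at most $2d$, and the coefficients of $s^0$ and $s^{2d}$ in
$M$ are $2^d(h_{d-1}-g_d)$ and $2^d(h_{d-1}+g_d)$. They do not both
vanish. So either $M(0)\neq 0$, or $\deg M=2d$. In the second case the
order of $M$ at $0$ is $2d-\deg m$, which is even. We may therefore
write
$$
M=a\,M_0^2\,\Pi_1\cdots\Pi_r,
$$
with $a\in\Q^*$, $M_0\in\Q[s]$ and $\Pi_1,\ldots,\Pi_r$ distinct monic
irreducible polynomials different from $s$.

Let $s_j$ be a root of $\Pi_j$ and $L_j=\Q(s_j)$. We claim that
$$
(-1,-A(s_j)B(s_j))=0\quad\mbox{in }\Br(L_j).
$$
If $z(s_j)=0$, then $s_j^2=-1$ and the claim is clear. Otherwise the
map $s\mapsto x$ is unramified at $s_j$. The function $g+hz$ vanishes
at $s_j$, and $h$ does not, because $g$ and $h$ are coprime. So $g-hz$
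does not vanish at $s_j$. Hence the multiplicity of $x(s_j)$ as a root
of $m$ equals that of $s_j$ as a root of $M$, which is odd. The claim
follows from (b). Thus (4.2) applies to $s_j$ in every
nonarchimedean completion of $L_j$.

Now let
$$
R=M(\sigma)M(\sigma^{-1}).
$$
It is a nonzero norm from $\Q(\sqrt{-15})$, so it is a positive
rational number and $(-1,R)$ splits over $\R$. We have
$$
\Pi_j(\sigma)\Pi_j(\sigma^{-1})=N_{L_j/\Q}(A(s_j)/2),
$$
so $R$ is a square in $\Q$ times the product of these norms. Since
$(-1,2)=0$, the projection formula and the first part of (4.2) show
that $(-1,R)$ splits over $\Q_p$ for every odd prime $p$.

In $\Q_2$ we have
$$
\Pi_j(\sigma)\Pi_j(-\sigma)=N_{(L_j\otimes\Q_2)/\Q_2}(s_j^2-\sigma^2),
$$
and $M(\sigma)M(-\sigma)$ is a square times the product of these
norms. By the second part of (4.2),
$$
(-1,\ M(\sigma)M(-\sigma))=0\quad\mbox{in }\Br(\Q_2).
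$$
Further, $x_0=x(\sigma^{-1})$ is a root of $c$, and
$m(x_0)=M(\sigma^{-1})M(-\sigma)$. By (c),
$$
(-1,\ -M(\sigma^{-1})M(-\sigma))=0\quad\mbox{in }\Br(\Q_2).
$$
Adding the last two relations, we find that $(-1,-R)$ splits over
$\Q_2$. So $(-1,R)=(-1,-1)\neq 0$ in $\Br(\Q_2)$.

The algebra $(-1,R)$ over $\Q$ is thus ramified at 2 and nowhere else.
This contradicts Hilbert reciprocity. \hfill $\Box$

\paragraph*{Theorem 4.4} We have $p(\Q(x,y))=7$. More generally, let
$X$ be a smooth projective integral surface over $\Q$ which has a
closed point of odd degree. Then $p(\Q(X))=7$.

\paragraph*{Proof.} The first assertion follows from (3.4) and (4.3).
For the second, (3.4) again gives the upper bound.

Let $Q\in X$ be a closed point of odd degree and $H$ a very ample
divisor on $X$. Let $X'$ be the blow-up of $X$ at $Q$, with
exceptional divisor $D$. For $n$ large and even, $nH-D$ is very ample
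on $X'$. Its self-intersection number over $\Q$ is $n^2H^2-\deg Q$,
which is odd. A general linear projection gives a finite morphism
$X'\to\PP^2_{\Q}$ of odd degree. So $\Q(X)$ is an extension of odd
degree of $\Q(x,y)$.

Let $f$ be as in (4.3). The form $6\qf{1}\perp\qf{-f}$ is anisotropic
over $\Q(x,y)$. By Springer's theorem ([L], VII.2.7) it remains
anisotropic over $\Q(X)$. Hence $p(\Q(X))\geq 7$. \hfill $\Box$

\section*{References}

\begin{enumerate}

\item[{[A]}] Arason, J.K., \emph{Cohomologische Invarianten
quadratischer Formen}, J. Algebra {\bf 36} (1975), 448--491.

\item[{[B]}] Benoist, O., \emph{The Pythagoras number of fields of
transcendence degree 1 over $\Q$}, preprint (2025).

\item[{[BLR]}] Bosch, S., L\"utkebohmert, W. and Raynaud, M.,
\emph{N\'eron Models}, Springer, 1990.

\item[{[C]}] Cassels, J.W.S., \emph{On the representation of rational
functions as sums of squares}, Acta Arith. {\bf 9} (1964), 79--82.

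\item[{[CEP]}] Cassels, J.W.S., Ellison, W.J. and Pfister, A.,
\emph{On sums of squares and on elliptic curves over function fields},
J. Number Theory {\bf 3} (1971), 125--149.

\item[{[CJ]}] Colliot-Th\'el\`ene, J.-L. and Jannsen, U., \emph{Sommes
de carr\'es dans les corps de fonctions}, C. R. Acad. Sci. Paris
S\'er. I {\bf 312} (1991), 759--762.

\item[{[CS]}] Colliot-Th\'el\`ene, J.-L. and Skorobogatov, A.N.,
\emph{The Brauer--Grothendieck Group}, Springer, 2021.

\item[{[GH]}] Gross, B.H. and Harris, J., \emph{Real algebraic
curves}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14} (1981), 157--182.

\item[{[GMS]}] Garibaldi, S., Merkurjev, A. and Serre, J.-P.,
\emph{Cohomological Invariants in Galois Cohomology}, University
Lecture Series 28, American Mathematical Society, 2003.

\item[{[I]}] Iskovskikh, V.A., \emph{A counterexample to the Hasse
principle for systems of two quadratic forms in five variables}, Mat.
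Zametki {\bf 10} (1971), 253--257.

\item[{[J]}] Jannsen, U., \emph{Hasse principles for
higher-dimensional fields}, Ann. of Math. {\bf 183} (2016), 1--71.

\item[{[JS]}] Jannsen, U. and Sujatha, R., \emph{Levels of function
fields of surfaces over number fields}, J. Algebra {\bf 251} (2002),
350--357.

\item[{[L]}] Lam, T.Y., \emph{Introduction to Quadratic Forms over
Fields}, GSM 67, American Mathematical Society, 2005.

\item[{[MS]}] Merkurjev, A.S. and Suslin, A.A., \emph{$K$-cohomology
of Severi--Brauer varieties and the norm residue homomorphism}, Izv.
Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 1011--1046.

\item[{[NSW]}] Neukirch, J., Schmidt, A. and Wingberg, K.,
\emph{Cohomology of Number Fields}, second edition, Springer, 2008.

\item[{[PS]}] Parimala, R. and Suresh, V., \emph{The $u$-invariant of
the function fields of $p$-adic curves}, Ann. of Math. {\bf 172}
(2010), 1391--1405.

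\item[{[Pf]}] Pfister, A., \emph{Quadratic Forms with Applications to
Algebraic Geometry and Topology}, London Math. Soc. Lecture Note
Series 217, Cambridge University Press, 1995.

\item[{[Po]}] Pourchet, Y., \emph{Sur la repr\'esentation en somme de
carr\'es des polyn\^omes \`a une ind\'etermin\'ee sur un corps de
nombres alg\'ebriques}, Acta Arith. {\bf 19} (1971), 89--104.

\item[{[W]}] Witt, E., \emph{Zerlegung reeller algebraischer
Funktionen in Quadrate. Schiefk\"orper \"uber reellem
Funktionenk\"orper}, J. reine angew. Math. {\bf 171} (1934), 4--11.

\end{enumerate}

\end{document}
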